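\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\TT}{\mathbb T}
\newcommand{\bk}{\mathbf k}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ok}{\bar k}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Aperiodic Frobenius products]{Algebraic independence of aperiodic Frobenius products, two-variable gamma values and zeta values}
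\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Papanikolas's theorem on periods of $t$-motives to infinite products of Frobenius twists of finitely many matrices, taken in an arbitrary order. As an application we determine all algebraic relations among the values of the geometric two-variable gamma function at rational $x$ and arbitrary $p$-adic $y$, the arithmetic gamma values at fractions, and the Carlitz zeta series weighted by an arbitrary function of the degree with values in a finite field.
\end{abstract}

\maketitle

\section{Introduction}

Up to an algebraic factor, the period matrix of a $t$-motive is the value of an infinite product $\Phi\,\Phi^{(1)}\Phi^{(2)}\cdots$ of Frobenius twists of one matrix. In this paper we show that the function field version of Grothendieck's period conjecture remains true when the matrix is allowed to change at every step, with no condition on the pattern of changes. This gives complete algebraic independence results for uncountable families of special values which are not periods.

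Let $A=\FF_q[\theta]$ and $k=\FF_q(\theta)$, of characteristic $p$, and let $A_+$ be the set of monic polynomials. Write $y\in\ZZ_p$ as $\sum y_iq^i$ with $0\le y_i<q$. Let $D_i$ be the product of the monic polynomials of degree $i$, and put $\langle a\rangle=a/\theta^{\deg a}$ for $a\in A_+$. The arithmetic factorial and the geometric two-variable factorial of Goss and Thakur \cite{G88,T91} are
\[
 y!=\prod_{i\ge0}\langle D_i\rangle^{y_i},\qquad
 \Pi(x,y)=\prod_{i\ge 0}\ \prod_{\substack{a\in A_+\\ \deg a=i}}\Bigl(1+\frac xa\Bigr)^{-y_i}.
\]
The second function is called $\Pi_{\rm geo}(x,y)$ in \cite{W22}, and at $y=1/(1-q)$ it is the usual geometric factorial. For a positive integer $n$ and any sequence $c=(c(d))_{d\ge0}$ with values in a finite extension of $\FF_q$, we put
\[
 \zeta(c,n)=\sum_{a\in A_+}\frac{c(\deg a)}{a^n}.
\]
For $c=1$ this is the Carlitz zeta value $\zeta_C(n)$. The $L$-values of the characters of constant field extensions arise from periodic $c$.

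We recall what is known about these numbers. The algebraic relations among the values $\Pi(x,1/(1-q))$, $x\in k$, were found by Anderson, Brownawell and Papanikolas \cite{ABP04}. From their linear independence criterion, Papanikolas \cite{P08} deduced that the transcendence degree of the periods of a $t$-motive is the dimension of its Galois group. With this tool Chang and Yu \cite{CY07} treated the $\zeta_C(n)$. Chang, Papanikolas, Thakur and Yu \cite{CPTY10} treated the $\zeta_C(n)$ together with the $y!$ for rational $y$, and \cite{CPY10} does the same for geometric gamma values. The two-variable function is among the open questions listed in \cite{CPTY10}. Wei \cite{W22} settled the case where $x$ and $y$ are both rational.

In all of these results the digits of $y$ and the sequence $c$ are eventually periodic, and this is what produces a $t$-motive. Without periodicity the published results known to us concern one number at a time. Examples are the transcendence of $y!$ for irrational $y$, due to Mend\`es France and Yao \cite{MFY97}, and the criteria in the tradition of Wade which are unified in \cite{Y06}.

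Our main result is Theorem~\ref{lifting}. In its simplest form, let $\Phi_0,\Phi_1,\dots$ be any sequence drawn from a finite set of matrices in $\GL_r(\ok(t))$ which are congruent to the identity for the Gauss norm. Suppose that each $\Phi_n^{(n)}$ is defined and invertible at $t=\theta$, and put
\[
 \Psi=\Phi_0\,\Phi_1^{(1)}\,\Phi_2^{(2)}\cdots .
\]
Then every algebraic relation over $\ok$ among the entries of $\Psi(\theta)$ is the specialization of a relation over $\ok(t)$ among the entries of $\Psi$. In general $\Psi$ satisfies no difference equation. Nevertheless it has a Galois group $\Gamma_\Psi$ (Theorem~\ref{galois}), and
\[
 \trdeg_{\ok}\ok(\Psi(\theta))=\trdeg_{\ok(t)}\ok(t)(\Psi)=\dim\Gamma_\Psi .
\]
The $t$-line can be replaced by any curve, and $\infty$ by any place. The equality of transcendence degrees in \cite{P08} is the case of a constant sequence.

As an application, Theorem~\ref{joint} gives all algebraic relations among the $\Pi(x,y)$ for $x\in k$ and $y\in\ZZ_p$, the $y!$ for rational $y$, and all the $\zeta(c,n)$. The answer for irrational $y$ differs from the rational case in two ways. First, Thakur's bracket no longer decides whether a gamma monomial is algebraic, and a second invariant is needed. Second, there are far fewer relations. If $f$ is a power of a prime and $y$ is irrational, then all $q^{\deg f}-1$ values $\Pi(a/f,y)$ at proper fractions are algebraically independent (Corollary~\ref{primepower}). We also prove that the aperiodic values are transcendental over the field generated by the periods of all $t$-motives (Corollary~\ref{notperiod}).

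Two neighbouring problems are not solved here. The number $y!$ for irrational $y$ is not given by a product of the above kind, so for such $y$ we treat $\Pi(x,y)$ but not the normalized quotient $\Pi(x,y)/y!$. We also obtain nothing about the Goss zeta function at non-integral exponents.

The proof of the main theorem uses neither \cite{ABP04} nor \cite{P08}. The argument of \cite{ABP04} needs the Taylor coefficients of $\Psi$ to be algebraic, and here they are usually transcendental. We work instead in the spirit of Mahler's method \cite{N96}, which Denis \cite{D06} brought to this subject. As in Adamczewski--Faverjon \cite{AF23}, we lift linear relations first. Given such a relation, we attach to each tail of the product a Pad\'e approximant chosen from a fixed finite set. The product formula forces these approximants to be arbitrarily accurate. Finiteness then forces consecutive ones to match exactly, and so they are not approximations at all. No zero estimate is required. Pad\'e approximation of tails was used for individual series by Duverney and Nishioka \cite{DN03}. The Galois group is obtained by Frobenius descent, an idea familiar from iterative differential Galois theory \cite{MP03}. In the applications we use Anderson's Coleman functions in the form given in \cite{ABP04}, and we adapt group-theoretic arguments from \cite{CY07,CPTY10}.

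\section{Frobenius products and their values}

\subsection{Notation}

\subsubsection{Fields}
Let $k_\infty=\FF_q((1/\theta))$. Let $\CC_\infty$ be the completion of an algebraic closure of $k_\infty$, with absolute value $|\cdot|$, and let $\ok$ be the algebraic closure of $k$ in $\CC_\infty$. Throughout this section $X$ is a smooth projective geometrically irreducible curve over $\FF_q$, and $\xi\in X(\ok)$ is a point which is not defined over $\overline{\FF}_q$. The basic example is the $t$-line with $\xi=\theta$.

We work over a finite extension $F\subset\ok$ of $k$ such that $\xi\in X(F)$. After enlarging $F$, we may assume that it contains the residue field $\FF$ of its completion $F_\infty\subset\CC_\infty$. Then $\FF$ is the constant field of $F$, the place $\infty$ of $F$ has degree one over $\FF$, and $F_\infty=\FF((z))$ for some $z\in F$. Put
\[
 \bk=\FF(X),\qquad K=F(X),\qquad \cK=\bk((z)).
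\]
The field $K$ is the fraction field of $\bk\otimes_\FF F$, and so it is a subfield of $\cK$. We write $\ord$ for the $z$-adic valuation on $\cK$ and on $F_\infty$. The Gauss norm is $\|f\|=|z|^{\ord f}$. These constructions are compatible with enlarging $F$, and we always take $F$ large enough for the finitely many objects under discussion to be defined over it. The order of a matrix is the least order of its entries.

\subsubsection{Twisting}
The twist $f\mapsto f^{(n)}$ of $\ok(X)$ is the identity on $\FF_q(X)$ and the $q^n$-th power map on $\ok$. For $n\ge0$ it extends to $\cK$ by continuity. It acts on matrices entry by entry, and it acts on points of $X$ through their coordinates. The points $\xi^{(-n)}$ are distinct. Hence for a fixed nonzero $f\in\ok(X)$, the function $f^{(n)}$ is regular and nonzero at $\xi$ for all large $n$.

\subsection{Frobenius products}\label{products}

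\begin{definition}
A \emph{Frobenius product} is a product
\[
 \Psi=\Phi_0\,\Phi_1^{(1)}\,\Phi_2^{(2)}\cdots\in\GL_r(\cK),\qquad \Phi_n\in\GL_r(\ok(X)),
\]
such that
\begin{enumerate}
\item[(F1)] the set $\{\Phi_n:n\ge0\}$ is finite;
\item[(F2)] $\|\Phi_n-1\|<1$ for all $n$;
\item[(F3)] $\Phi_n^{(n)}$ is regular and invertible at $\xi$ for all $n$.
\end{enumerate}
Its \emph{value} is $\Psi(\xi)=\Phi_0(\xi)\,\Phi_1^{(1)}(\xi)\,\Phi_2^{(2)}(\xi)\cdots\in\GL_r(F_\infty)$.
\end{definition}

Given (F1), condition (F3) holds automatically for large $n$. The convergence of $\Psi(\xi)$ is checked below. We put
\[
 \Theta_N=\Phi_0\Phi_1^{(1)}\cdots\Phi_{N-1}^{(N-1)},\qquad
 \Psi_N=\Phi_N\Phi_{N+1}^{(1)}\Phi_{N+2}^{(2)}\cdots,
\]
so that $\Psi=\Theta_N\Psi_N^{(N)}$ and $\Psi_N=\Phi_N\Psi_{N+1}^{(1)}$. By (F1) and (F2),
\begin{equation}\label{finite}
 \text{for each $m$, the $\Psi_N$ fall into finitely many classes modulo $z^m$.}
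\end{equation}

If $\#\FF=q^\ell$, we can group the factors $\ell$ at a time and regard $X$ as a curve over $\FF$. This changes neither $\Psi$ nor $\Psi(\xi)$. Until the end of Section~\ref{groups} we therefore assume that $\FF=\FF_q$. Twisting is then the substitution $z\mapsto z^q$ on $\cK=\bk((z))$. We write $z_N=z^{q^N}$.

Evaluation at $\xi$ embeds $\bk$ in $F$, and we denote the image by $\bk(\xi)$. With a new variable $Z$, we obtain an embedding of fields
\[
 \cK\to F((Z)),\qquad f=\sum f_mz^m\ \longmapsto\ f^*=\sum f_m(\xi)Z^m,
\]
which satisfies $(f^{(N)})^*(Z)=f^*(Z^{q^N})$. If $f=\sum a_i\otimes b_i$ lies in $\bk\otimes F$, then $f^*$ has bounded coefficients, and
\begin{equation}\label{evaluate}
 f^*(z_N)=\sum a_i(\xi)\,b_i^{q^N}=f^{(N)}(\xi).
\end{equation}
The local ring of $K$ at $\xi$ is a localization of $\bk\otimes F$. So for every $f\in K$ the series $f^*$ is meromorphic on $|Z|<1$, and $f^*(z_N)=f^{(N)}(\xi)$ whenever $f^{(N)}$ is regular at $\xi$.

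By (F1) and (F2) there is a constant $C\ge1$ such that every $\Phi_n^*$ has the form
\begin{equation}\label{growth}
 1+\sum_{m\ge1}M_mZ^m,\qquad |M_m|\le C^m .
\end{equation}
The matrices of this form make up a group which is $Z$-adically closed and stable under $Z\mapsto Z^q$. Hence all the $\Psi_N^*$ and their inverses have the form \eqref{growth}. It follows that $\Psi^*=\Theta_N^*(Z)\,\Psi_N^*(Z^{q^N})$ is meromorphic on $|Z|<1$ and regular at $Z=z$. Since $\Psi_N^*(z_N)\to1$, the product $\Psi(\xi)$ converges, and
\begin{equation}\label{value}
 \Psi(\xi)=\Psi^*(z)=\Theta_N(\xi)\,\Psi_N^*(z_N)\qquad\text{for all large }N.
\end{equation}
In particular, a polynomial relation among the entries of $\Psi$, with coefficients in $K$ which are regular at $\xi$, specializes to a relation among the entries of $\Psi(\xi)$.

\subsection{The lifting theorem}

The following proposition is the heart of the paper.

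\begin{proposition}\label{linear}
Let $\Psi$ be a Frobenius product and let $\tau\in\Mat_{1\times r}(F)$. There is a row $L\in\Mat_{1\times r}(K)$, regular at $\xi$ and with $L(\xi)=\tau$, such that
\[
 L\,\Psi\,e=0\quad\text{for every }e\in\Mat_{r\times1}(\bk)\text{ with }\tau\,\Psi(\xi)\,e(\xi)=0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} Choose $T\in\GL_r(\bk)$ such that $\tau\Psi(\xi)T(\xi)=(\sigma,0)$, where the row $\sigma$ has $s$ entries which are linearly independent over $\bk(\xi)$. The matrix $T$ is fixed by twisting. Replacing $\Phi_n$ by $T^{-1}\Phi_nT$ and $\tau$ by $\tau T(\xi)$, we may assume that
\[
 \tau\Psi(\xi)=(\sigma,0).
\]
The columns $e$ in the statement are now those whose first $s$ entries vanish. So we must find $L$ such that the last $r-s$ entries of $L\Psi$ vanish. If $s=0$ or $s=r$ we take $L=\tau$. Assume that $0<s<r$.

Write the first $s$ rows of $\Psi_N^{-1}$ as $U_N\cdot(1,B_N)$, where $U_N\equiv1\pmod z$ has size $s\times s$ and $B_N\equiv0\pmod z$ has size $s\times(r-s)$. The coefficients of $Z^m$ in $U_N^*$ and $B_N^*$ are bounded by $C^m$. From $\Psi_N^{-1}\Phi_N=(\Psi_{N+1}^{(1)})^{-1}$ we get
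\begin{equation}\label{recursion}
 (1,B_N)\,\Phi_N\begin{pmatrix}-B_{N+1}^{(1)}\\ 1\end{pmatrix}=0 .
\end{equation}
Split the row $\tau_N=\tau\Theta_N(\xi)\in\Mat_{1\times r}(F)$ as $(\tau_N',\tau_N'')$, where $\tau'_N$ has $s$ entries. By \eqref{value}, for large $N$ we have $\tau_N=(\sigma,0)\Psi_N^*(z_N)^{-1}$. Therefore
\begin{equation}\label{tau}
 \tau_N''=\tau_N'\,B_N^*(z_N),\qquad \tau_N'=\sigma\,U_N^*(z_N)\longrightarrow\sigma .
\end{equation}
We shall prove that $B_N$ has entries in $K$ for all large $N$.

\emph{Step 2: heights.} For a matrix $\alpha$ over $F$, let $h(\alpha)$ be the degree of the least effective divisor of $F$ which bounds the poles of the entries of $\alpha$ at all places other than $\infty$. This function is subadditive for sums and for products. The product formula gives
\begin{equation}\label{liouville}
 \ord\alpha\le h(\alpha)\qquad\text{if }\alpha\ne0 .
\end{equation}
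By (F1), the entries of $\Phi_n^{(n)}(\xi)$ are, for large $n$, quotients of expressions \eqref{evaluate} formed from finitely many $a_i$ and $b_i$. Such an expression has $O(q^n)$ zeros and poles. So $h(\Phi_n^{(n)}(\xi))=O(q^n)$, and there is a positive integer $c$ such that
\[
 h(\tau_N)\le c\,q^N\qquad\text{for all }N.
\]

\emph{Step 3: Pad\'e approximants.} Let $g$ be the genus of $F$, and put $\kappa=s(r-s)$ and $M=(\kappa+1)g+\kappa c$. Let $\mathcal O_M$ be the space of elements of $F$ which are regular away from $\infty$ and have order at least $-M$. Its dimension over $\FF$ is at least $M+1-g$. We look for $Q_N\in\bk\otimes\mathcal O_M$ and an $s\times(r-s)$ matrix $P_N$ over $\bk\otimes\mathcal O_M$, not both zero, such that
\[
 R_N:=Q_NB_N-P_N\quad\text{satisfies}\quad\ord R_N\ge c+1 .
\]
This is a system of $\kappa(M+c+1)$ linear equations over $\bk$. The number of unknowns is at least $(\kappa+1)(M+1-g)=\kappa(M+c+1)+1$, so there is a solution.

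The space $\mathcal O_M$ has a basis whose elements have distinct orders, all at most $0$. Hence every nonzero element of $\bk\otimes\mathcal O_M$ has order at most $0$, and it follows that $Q_N\neq0$. The system depends only on $B_N$ modulo $z^{M+c+1}$. By \eqref{finite}, we can therefore choose all the pairs $(Q_N,P_N)$ from one finite set. The coefficient of $Z^m$ in $R_N^*$ is then bounded by $C'C^m$, with $C'$ independent of $N$.

\emph{Step 4: the order of $R_N$ tends to infinity.} By \eqref{evaluate} and \eqref{tau}, for large $N$ the row
\[
 \alpha_N:=\tau_N'\,R_N^*(z_N)=Q_N^{(N)}(\xi)\,\tau_N''-\tau_N'\,P_N^{(N)}(\xi)
\]
has entries in $F$. When \eqref{evaluate} is applied to $Q_N$ and $P_N$, the $b_i$ have no poles away from $\infty$, and the $a_i$ lie in a finite set. Since $\alpha_N$ is linear in $\tau_N$, we get $h(\alpha_N)\le cq^N+O(1)$. On the other hand, $\ord R_N\ge c+1$ and the $\tau'_N$ are bounded, so $\ord\alpha_N\ge(c+1)q^N-O(1)$. By \eqref{liouville},
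\begin{equation}\label{vanish}
 \tau_N'\,R_N^*(z_N)=0\qquad\text{for all large }N.
\end{equation}

Suppose that $\ord R_N$ takes the same finite value $m$ for infinitely many $N$. By \eqref{finite} we can pass to a subsequence on which the coefficient of $z^m$ in $R_N$ is a fixed nonzero matrix $R$ over $\bk$. Divide \eqref{vanish} by $z_N^m$ and let $N\to\infty$ along this subsequence. We obtain $\sigma R(\xi)=0$, which contradicts the linear independence of the entries of $\sigma$ over $\bk(\xi)$. Hence $\ord R_N\to\infty$.

\emph{Step 5: the approximants are exact.} The matrices $\widetilde B_N=P_N/Q_N$ form a finite set of matrices over $K$, and $\ord(B_N-\widetilde B_N)\to\infty$. So the matrices
\[
 (1,\widetilde B_N)\,\Phi_N\begin{pmatrix}-\widetilde B_{N+1}^{(1)}\\ 1\end{pmatrix}
\]
also form a finite set, and by \eqref{recursion} their orders tend to infinity. Therefore there is an $N_0$ such that, for all $N\ge N_0$, these matrices vanish and $\widetilde B_N\equiv0\pmod z$. The vanishing says that $\Phi_N$ maps the kernel of $(1,\widetilde B_{N+1}^{(1)})$ into the kernel of $(1,\widetilde B_N)$. By induction on $j$,
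\[
 (1,\widetilde B_N)\,\Phi_N\Phi_{N+1}^{(1)}\cdots\Phi_{N+j-1}^{(j-1)}
 \begin{pmatrix}-\widetilde B_{N+j}^{(j)}\\ 1\end{pmatrix}=0
 \qquad(N\ge N_0).
\]
As $j\to\infty$ we have $\widetilde B_{N+j}^{(j)}\to0$. Hence the last $r-s$ columns of $(1,\widetilde B_N)\Psi_N$ vanish. The same holds for $(1,B_N)\Psi_N$, by the definition of $B_N$. The lower right block of $\Psi_N$ is invertible, so $B_N=\widetilde B_N$ for all $N\ge N_0$.

\emph{Step 6: conclusion.} The $B_N$ with $N\ge N_0$ lie in a finite set of matrices over $K$. So we can fix $N\ge N_0$ such that $B_N^{(N)}$ is regular at $\xi$ and \eqref{tau} holds. Put
\[
 L=\tau_N'\,(1,B_N^{(N)})\,\Theta_N^{-1}.
\]
By (F3) this row is regular at $\xi$, and by \eqref{tau} its value there is $\tau_N\Theta_N(\xi)^{-1}=\tau$. Finally, the last $r-s$ entries of $L\Psi=\tau'_N\bigl((1,B_N)\Psi_N\bigr)^{(N)}$ vanish.
\end{proof}

\begin{theorem}\label{lifting}
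Let $\Psi$ be a Frobenius product, and let $Y$ be an $r\times r$ matrix of variables. Suppose that $Q\in\ok[Y]$ satisfies $Q(\Psi(\xi))=0$. Then there is a polynomial $\widetilde Q\in\ok(X)[Y]$ of the same degree, with coefficients regular at $\xi$, which specializes to $Q$ at $\xi$ and satisfies $\widetilde Q(\Psi)=0$. Moreover,
\[
 \trdeg_{\ok}\ok(\Psi(\xi))=\trdeg_{\ok(X)}\ok(X)(\Psi).
\]
\end{theorem}

\begin{proof}
Let $\mathbf m(Y)$ be the column of all monomials of degree at most $d$ in the entries of $Y$. We have $\mathbf m(SY)=\varrho(S)\mathbf m(Y)$, where $\varrho$ is a polynomial representation of $\GL_r$ over $\FF_p$. The matrices $\varrho(\Phi_n)$ satisfy (F1)--(F3). Their Frobenius product is $\varrho(\Psi)$, and its value is $\varrho(\Psi(\xi))$. Write $Q=\tau\,\mathbf m(Y)$ and apply Proposition~\ref{linear} to $\varrho(\Psi)$ with $e=\mathbf m(1)$. Then $\widetilde Q=L\,\mathbf m(Y)$ is the required polynomial.

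The $K$-linear relations among the entries of $\mathbf m(\Psi)$ which are regular at $\xi$ form a saturated submodule of a free module over the local ring at $\xi$. So their specializations form an $F$-space of the same dimension as the space of all $K$-linear relations. By \eqref{value} and the first part, this $F$-space is exactly the space of relations among the entries of $\mathbf m(\Psi(\xi))$. Hence the algebras $K[\Psi]$ and $F[\Psi(\xi)]$, filtered by degree, have the same Hilbert function. They therefore have the same dimension.
\end{proof}

\subsection{The Galois group}\label{groups}

Let $W\subset\GL_r/K$ be the Zariski closure of $\Psi$ over $K$, that is, $W=\operatorname{Spec}K[\Psi,1/\det\Psi]$.

\begin{theorem}\label{galois}
There is a smooth closed subgroup $\Gamma_\Psi$ of $\GL_r/\bk$ such that $W_\cK=\Psi\cdot(\Gamma_\Psi)_\cK$. It has the following properties.
\begin{enumerate}
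\item[(a)] $\dim\Gamma_\Psi=\trdeg_{\ok}\ok(\Psi(\xi))$.
\item[(b)] Let $\Gamma_\Psi^\circ$ be the identity component. If $R\in K[Y,1/\det Y]$ is constant on $\Psi\cdot(\Gamma_\Psi^\circ)_\cK$, then $R(\Psi)$ is algebraic over $K$.
\item[(c)] If $\Psi=\Psi'\oplus\Psi''$ is a block sum of Frobenius products, then projection to the first block maps $\Gamma_\Psi$ onto $\Gamma_{\Psi'}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The elements $1,z,\dots,z^{q^N-1}$ span $K$ over $K^{(N)}$, and they are linearly independent over $\cK^{(N)}=\bk((z_N))$. So $K$ and $\cK^{(N)}$ are linearly disjoint over $K^{(N)}$. The matrix $\Psi_N^{(N)}$ has entries in $\cK^{(N)}$. Hence its Zariski closure over $K$, which is $\Theta_N^{-1}W$, is defined over $K^{(N)}$. It follows that
\[
 \Psi^{-1}W_\cK=(\Psi_N^{(N)})^{-1}\,\Theta_N^{-1}W_\cK
\]
is defined over $\cK^{(N)}$ for every $N$. Its smallest field of definition therefore lies in $\bigcap_N\bk((z_N))=\bk$. This defines a closed subscheme $\Gamma=\Gamma_\Psi$ of $\GL_r/\bk$ which contains $1$.

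If $u$ is a separating element of $\bk$, then $\{u,z\}$ is a $p$-basis of $K$. The derivations $\partial_u$ and $\partial_z$ extend to $\cK$, so $\{u,z\}$ remains $p$-independent in $\cK$, and $\cK/K$ is separable. Thus $W$ and $\Gamma$ are geometrically reduced.

Let $\gamma\in\Gamma(\bk')$ with $\bk'/\bk$ finite, and let $Q$ belong to the ideal $I$ of $W$. Then $Q(Y\gamma)$ vanishes at $Y=\Psi$. Expanding in a basis of $\bk'/\bk$, we see that $Q(Y\gamma)\in I\otimes_\bk\bk'$. Hence $W\gamma\subset W$, and so $\Gamma\gamma\subset\Gamma$. A closed submonoid of an algebraic group is a subgroup, so $\Gamma$ is a group. It is smooth because it is geometrically reduced.

Part (a) follows from $\dim\Gamma=\dim W$ and Theorem~\ref{lifting}. For (b), suppose that $R(\Psi)$ is transcendental over $K$. Then $R\colon W\to\mathbb A^1_K$ is dominant, and hence flat. It remains flat over $\cK$, so it is not constant on any irreducible component of $W_\cK$. In (c), the projection from $W$ to the Zariski closure of $\Psi'$ is dominant. So the image of $\Gamma_\Psi$ is a dense closed subgroup of $\Gamma_{\Psi'}$.
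\end{proof}

By construction, if $\Psi$ lies in a closed subgroup of $\GL_r$ defined over $\bk$, then so does $\Gamma_\Psi$.

\begin{remark}
Nothing so far has used the fact that the chosen place of $F$ lies over the infinite place of $k$. Theorems~\ref{lifting} and~\ref{galois} hold at every place, with the same proofs.
\end{remark}

\subsection{The case of $t$-motives}\label{motives}

Let $\TT$ be the Tate algebra in $t$ over $\CC_\infty$. A rigid analytically trivial Anderson $t$-motive is given by matrices $\Phi\in\Mat_r(\ok[t])$ and $\Psi\in\GL_r(\TT)$ such that
\[
 \det\Phi\in\ok^\times\cdot(t-\theta)^s,\qquad \Psi^{(-1)}=\Phi\Psi .
\]
The entries of $\Psi$ are entire, and the period matrix is $\Psi(\theta)^{-1}$ \cite{P08}. We check that, up to an algebraic factor, $\Psi$ is the Frobenius product of a constant sequence.

Choose $B\in\Mat_r(\ok[t])$ with $\|B-\Psi\|<\|\Psi^{-1}\|^{-1}$. Then $\Psi'=B^{-1}\Psi$ satisfies $\|\Psi'-1\|<1$, and the same inequality holds on a disc of radius slightly larger than $1$. The matrix
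\[
 \Phi'=\Psi'\,(\Psi'^{(1)})^{-1}=B^{-1}\Phi^{(1)}B^{(1)}
\]
is rational and satisfies $\|\Phi'-1\|<1$. For large $n$ the constant sequence $\Phi'^{(n)}$ satisfies (F1)--(F3). Its Frobenius product is $\Psi'^{(n)}$, with value $\Psi'^{(n)}(\theta)$. Finally
\[
 \Psi=\bigl(\Phi^{(1)}\cdots\Phi^{(n)}B^{(n)}\bigr)\,\Psi'^{(n)},
\]
and the factor in parentheses is regular and invertible at $\theta$. Thus Theorem~\ref{lifting} contains the equality of transcendence degrees proved in \cite{P08}.

\section{Gamma values and Frobenius products}

\subsection{Gamma values and their symbols}

Adding a polynomial to $x$ changes $\Pi(x,y)$, when it is defined, by a factor in $k^\times$. So by a \emph{gamma value} we mean either $\Pi(x,y)$ with $x\in k$, $0<|x|<1$ and $y\in\ZZ_p$, or $y!$ with $y\in\QQ\cap\ZZ_p$.

Put $y^{[j]}=\sum_{i\ge j}y_iq^{i-j}$. For rational $y$ this is an eventually periodic sequence of rational numbers. The formula $D_i=\prod_{l<i}(\theta^{q^i}-\theta^{q^l})$ gives
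\begin{equation}\label{factorial}
 \langle D_i\rangle=\prod_{j=1}^i(1-\theta^{1-q^j})^{q^{i-j}},\qquad
 y!=\prod_{j\ge1}(1-\theta^{1-q^j})^{y^{[j]}} .
\end{equation}
In particular, $(-1)!$ is an algebraic multiple of the Carlitz period $\tilde\pi$.

The group $\mathcal G=\varprojlim(A/f)^\times$ acts on $k/A$. For $x\in k/A$, let $\{x\}$ be the representative of absolute value less than $1$. We call it monic if its leading coefficient in $k_\infty$ is $1$. Let $\mathcal S$ be the $\QQ$-vector space of sequences $(s_j)$ of rational numbers, modulo those which are eventually zero. For a monic prime $\fp$, put
\[
 w_\fp(x)=m+\frac1{q^{\deg\fp}-1}
\]
if $\fp^m$ exactly divides the denominator of $x$ and $m\ge1$. Put $w_\fp(x)=0$ if $\fp$ does not divide the denominator.

\begin{definition}
The \emph{symbol} of a gamma value is a pair $(\beta,\varepsilon)$, consisting of a map $\beta\colon\mathcal G\to\mathcal S$ and an element $\varepsilon\in\bigoplus_{\fp\ne\theta}\QQ_p/\QQ$. For $\Pi(x,y)$ it is given by
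\[
 \beta(a)=\begin{cases}(-y_{j-\nu})_j&\text{if $\{ax\}$ is monic of degree $-\nu$,}\\
 0&\text{if $\{ax\}$ is not monic,}\end{cases}
 \qquad \varepsilon_\fp=w_\fp(x)\,y .
\]
For $y!$ it is given by $\beta(a)=(y^{[j]})_j$ and $\varepsilon=0$. The symbol of a monomial in gamma values is defined by linearity.
\end{definition}

The component $\beta$ extends the brackets of \cite{T91,ABP04,W22}. The component $\varepsilon$ vanishes for rational $y$. It is needed because of identities such as
\[
 \prod_{b\in\FF_q^\times}\frac{\Pi(b/(\theta+1),y)}{\Pi(b/\theta,y)}=\Bigl(1+\frac1\theta\Bigr)^{qy},
\]
which follows from \eqref{multiplication} below. The left side has $\beta=0$, but the right side is transcendental for irrational $y$.

\subsection{Coleman functions}\label{coleman}

Fix $f\in A_+$ of positive degree. Let $X$ be the $f$-th Carlitz cyclotomic curve over $\FF_q$. It is a Galois cover of the $t$-line with group $(A/f)^\times$. Let $U\subset X$ be the inverse image of the affine line. The points above $t=\theta$ are labelled $\xi_a$ for $a\in(A/f)^\times$, and we take $\xi=\xi_1$.

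We use the following facts from \cite[\S6.3]{ABP04}; our $G_x$ is the first twist of the Coleman function $g_x$ defined there. For each nonzero $x\in f^{-1}A/A$ there is a regular function $G_x\in\ok[U]$ with these two properties.
\begin{enumerate}
\item[(C1)] For all $i\ge0$ and all $a\in(A/f)^\times$,
\[
 G_x^{(i)}(\xi_a)=\prod_{b\in A_+,\ \deg b=i}\Bigl(1+\frac{\{ax\}}b\Bigr).
\]
\item[(C2)] The divisor of $G_x$ on $U$ is the sum of the points $\xi_a^{(\nu)}$, taken over the pairs $(a,\nu)$ such that $\{ax\}$ is monic of degree $-\nu$.
\end{enumerate}
By (C1) we have $G_x^{(i)}(\xi)\to1$. In the notation of Section~\ref{products}, this says that $(G_x-1)^*$ vanishes at $Z=0$. Hence $\|G_x-1\|<1$. Put $\phi=1-t/\theta^q$. By (C1) and \eqref{factorial}, the Frobenius products
\[
 \prod_{i\ge0}\bigl(G_x^{(i)}\bigr)^{-y_i}\qquad\text{and}\qquad
 \prod_{i\ge0}\bigl(\phi^{(i)}\bigr)^{b\,y^{[i+1]}}
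\]
have the values $\Pi(x,y)$ and $(y!)^b$. In the second product $y$ is rational and $b$ is its denominator. For questions of algebraicity we may replace each $y!$ by $(y!)^b$, and we do so without further comment.

In this way every gamma monomial $\mu$, for a suitable $f$, is the value of a Frobenius product $E_\mu$ of size one. The factors of $E_\mu$ tend to $1$ uniformly on bounded subsets of $U(\CC_\infty)$. So $E_\mu$ is also a meromorphic function on $U(\CC_\infty)$. A polynomial identity for $E_\mu$ which holds in $\cK$ holds on the affinoid $|t|\le1$, and hence on all of $U(\CC_\infty)$. By (C2), the zeros and poles of $E_\mu$ lie among the points $\xi_a^{(j)}$, and the first component of the symbol of $\mu$ is
\begin{equation}\label{orders}
 \beta(a)=\bigl(\text{the order of $E_\mu$ at $\xi_a^{(j)}$}\bigr)_j .
\end{equation}

\begin{lemma}\label{norm}
Let $\kappa_x=\prod_\fp\langle\fp\rangle^{w_\fp(x)}$, an algebraic one-unit of $k_\infty$. The norm of $\kappa_xG_x$ to the $t$-line is a monomial in the polynomials $1-t/\theta^{q^\nu}$, $\nu\ge1$.
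\end{lemma}

\begin{proof}
A function in $\ok(X)$ is determined by the values at $\xi$ of its twists. So (C1) shows that the conjugates of $G_x$ are the $G_{ax}$.

Let $e$ be a monic divisor of $f$, of degree $d$. As $b$ runs over the nonzero polynomials of degree less than $d$, (C1) gives
\[
 \prod_bG_{b/e}^{(i)}(\xi)=\frac{D_{i+d}}{e^{q^{i+d}}D_i^{q^d}}
 =\langle e\rangle^{-q^{i+d}}\prod_{\nu=1}^d\bigl(1-\theta^{1-q^{i+\nu}}\bigr)^{q^{d-\nu}} .
\]
For the second equality, we note that the left side is a one-unit and apply \eqref{factorial}. This holds for all $i$, so
\begin{equation}\label{multiplication}
 \prod_bG_{b/e}=\langle e\rangle^{-q^d}\prod_{\nu=1}^d\bigl(1-t/\theta^{q^\nu}\bigr)^{q^{d-\nu}} .
\end{equation}

Let $g$ be the denominator of $x$, and put $\varphi(g)=\#(A/g)^\times$. By M\"obius inversion, the product of the $\varphi(g)$ functions $G_{x'}$ with $x'$ of denominator $g$ is a monomial in the $1-t/\theta^{q^\nu}$ and the $\langle\fp\rangle$. The exponent of $\langle\fp\rangle$ is
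\[
 -\sum_{e\mid g}\operatorname{M\ddot ob}(g/e)\,q^{\deg e}\ord_\fp(e)=-\varphi(g)\,w_\fp(x).
\]
The norm of $G_x$ is the $\varphi(f)/\varphi(g)$-th power of this product, and the norm of $\kappa_x$ is $\kappa_x^{\varphi(f)}$. So the powers of $\langle\fp\rangle$ cancel.
\end{proof}

\subsection{Determining the algebraic relations among gamma values}

The next lemma is a variant of a theorem of Mend\`es France and van der Poorten \cite{MFP86}.

\begin{lemma}\label{powers}
A finite product $\omega=\prod_{\fp\ne\theta}\langle\fp\rangle^{e_\fp}$ with $e_\fp\in\ZZ_p$ is algebraic over $k$ if and only if all the $e_\fp$ are rational.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. Suppose that $\omega$ is algebraic, and choose integers $m_\fp\equiv e_\fp\pmod{p^N}$. Then $\omega\prod\langle\fp\rangle^{-m_\fp}$ is a $p^N$-th power in $k_\infty$. Since $k_\infty/k$ is separable, it is a $p^N$-th power in $k(\omega)$. So if $v$ is a normalized valuation of $k(\omega)$ above $\fp$, then $v(\omega)\equiv e_\fp v(\fp)\pmod{p^N}$. This holds for all $N$, and therefore $e_\fp=v(\omega)/v(\fp)$.
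\end{proof}

\begin{proposition}\label{monomial}
A gamma monomial $\mu$ is algebraic over $k$ if and only if its symbol $(\beta,\varepsilon)$ is zero.
\end{proposition}

\begin{proof}
If $\mu$ is algebraic, then $E_\mu$ is algebraic over $\ok(X)$ by Theorem~\ref{lifting}. It then has only finitely many zeros and poles, so $\beta=0$ by \eqref{orders}. It remains to show that when $\beta=0$, the number $\mu$ is algebraic exactly when $\varepsilon=0$.

Assume that $\beta=0$. Let $\widetilde E$ be the product obtained from $E_\mu$ by replacing each $G_x$ with $\kappa_xG_x$. Since $\prod_i\kappa_x^{-y_iq^i}=\kappa_x^{-y}$, we have
\[
 E_\mu=\widetilde E\cdot\prod_{\fp\ne\theta}\langle\fp\rangle^{e_\fp},
\]
where $e_\fp\in\ZZ_p$ represents $\varepsilon_\fp$. By Lemma~\ref{powers} it suffices to show that $\widetilde E(\xi)$ is algebraic.

The function $\widetilde E$ has finitely many zeros and poles on $U$. An analytic function without zeros on a non-archimedean punctured disc is meromorphic at the puncture, as its Newton polygon shows. So $\widetilde E$ is meromorphic on the complete curve $X$, and hence is a rational function over $\CC_\infty$. Its divisor is supported on $X(\ok)$, so $\widetilde E=\lambda E_0$ with $\lambda\in\CC_\infty^\times$ and $E_0\in\ok(X)$.

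By Lemma~\ref{norm}, the norm of $\widetilde E$ has the form $\prod_j(1-t/\theta^{q^j})^{m_j}$. It has a finite divisor, so almost all $m_j$ vanish, and the norm lies in $k(t)$. Thus $\lambda^{\varphi(f)}\in\ok$, and $\widetilde E(\xi)\in\ok$.
\end{proof}

\begin{theorem}\label{gamma}
The transcendence degree over $\ok$ of a finite set of gamma values is the dimension of the $\QQ$-vector space spanned by their symbols.
\end{theorem}

\begin{proof}
By Proposition~\ref{monomial}, every linear relation among symbols gives an algebraic monomial. It remains to show that gamma values $\mu_1,\dots,\mu_m$ with independent symbols are algebraically independent.

Let $\Psi$ be the diagonal Frobenius product with entries $E_{\mu_1},\dots,E_{\mu_m}$. Then $\Gamma_\Psi\subset\GG_m^m$. If $\dim\Gamma_\Psi<m$, then some nontrivial character of $\GG_m^m$ is trivial on $\Gamma_\Psi^\circ$. By Theorem~\ref{galois}(b), the corresponding monomial in the $E_{\mu_i}$ is algebraic over $K$. Its value is then algebraic by Theorem~\ref{lifting}, and this contradicts Proposition~\ref{monomial}. So $\dim\Gamma_\Psi=m$, and we conclude by Theorem~\ref{galois}(a).
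\end{proof}

We shall use the following elementary fact several times. A sequence which takes finitely many values, and which eventually satisfies a nontrivial linear recurrence with an eventually periodic right-hand side, is itself eventually periodic.

\begin{corollary}\label{primepower}
Let $y\in\ZZ_p$ be irrational and let $\fp$ be a monic prime. The values $\Pi(x,y)$, for $x\in A[1/\fp]$ with $0<|x|<1$, are algebraically independent over the field generated by $\ok$ and the arithmetic gamma values at all fractions.
\end{corollary}

\begin{proof}
Suppose not. By Theorem~\ref{gamma}, some nontrivial monomial $\prod_x\Pi(x,y)^{n(x)}$ has the same symbol as a monomial in arithmetic gamma values at fractions. So all its sequences $\beta(a)$ are eventually periodic.

Among the $x$ with $n(x)\ne0$, choose $x_0$ with the largest denominator $\fp^m$, and choose $a$ with $\{ax_0\}=1/\fp^m$. Then $\beta(a)=(-\sum_\nu n_\nu y_{j-\nu})_j$, where $n_\nu$ is the sum of the $n(x)$ for which $\{ax\}$ is monic of degree $-\nu$. For $\nu=m\deg\fp$ only $x_0$ contributes, so $n_\nu\ne0$. Hence the digits of $y$ are eventually periodic, a contradiction.
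\end{proof}

\section{Algebraic independence of gamma values and zeta values}

\subsection{Weighted zeta values}

Let $\mathcal C$ be the $\overline{\FF}_q$-vector space of sequences in $\overline{\FF}_q$ which take finitely many values. Put $S_d(n)=\sum a^{-n}$, the sum being over the monic $a$ of degree $d$. Then $\zeta(c,n)=\sum_dc(d)S_d(n)$ is linear in $c$, and
\begin{equation}\label{frobenius}
 \zeta(c^p,pn)=\zeta(c,n)^p .
\end{equation}
So we need only consider $n$ prime to $p$. Let $\mathcal C_n\subset\mathcal C$ be the space of eventually constant sequences if $q-1$ divides $n$, and the space of eventually zero sequences otherwise. The Euler--Carlitz relation says that $\zeta_C(n)\in k\,\tilde\pi^n$ when $q-1$ divides $n$. Hence
\begin{equation}\label{euler}
 \zeta(c,n)\in\ok+\ok\,\tilde\pi^n\qquad\text{for }c\in\mathcal C_n .
\end{equation}

\subsubsection{The Anderson--Thakur polynomials}
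Put $\eta=(-\theta)^{-q/(q-1)}$, $\overline\Omega=\prod_{i\ge0}\phi^{(i)}$ and $\Omega=\eta\,\overline\Omega$. The zeros of $\Omega$ are the points $\theta^{q^j}$ for $j\ge1$, and $\Omega(\theta)=-1/\tilde\pi$. Anderson and Thakur \cite{AT90,AT09} proved that for each $n\ge1$ there are a nonzero $\Gamma_n\in A$ and a polynomial $H_n\in A[t]$, with $\|H_n\|<|\theta|^{nq/(q-1)}$, such that
\begin{equation}\label{AT}
 (H_n\Omega^n)^{(d)}(\theta)=\Gamma_n\,\Omega(\theta)^n\,S_d(n)\qquad(d\ge0).
\end{equation}
(Their notation for this polynomial is $H_{n-1}$.) Since $H_n\Omega^n$ is entire and has Gauss norm less than $1$, the series
\[
 \cL_{c,n}=\sum_{d\ge0}c(d)\,(H_n\Omega^n)^{(d)}
\]
is entire. Its value at $\theta$ is $\Gamma_n\Omega(\theta)^n\zeta(c,n)$.

\subsubsection{The associated Frobenius product}
Fix a finite set $\mathcal N$ of positive integers prime to $p$. For each $n\in\mathcal N$, fix sequences $c_{n1},\dots,c_{nb_n}\in\mathcal C$ which are linearly independent modulo $\mathcal C_n$, and put $b=\sum b_n$. Let $\mathbf c_n(d)$ be the column of the $c_{ni}(d)$, and let $\cL_n$ be the column of the functions $\cL_{ni}=\cL_{c_{ni},n}$. The matrices
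\[
 \Phi_d=[\phi]\oplus\bigoplus_{n\in\mathcal N}
 \begin{bmatrix}\phi^n&0\\ \mathbf c_n(d)^{(-d)}\,\eta^nH_n\phi^n&1_{b_n}\end{bmatrix}
\]
satisfy (F1)--(F3) on the $t$-line, with $\xi=\theta$. Their Frobenius product is
\[
 \Psi_\zeta=[\,\overline\Omega\,]\oplus\bigoplus_{n\in\mathcal N}
 \begin{bmatrix}\overline\Omega^{\,n}&0\\ \cL_n&1_{b_n}\end{bmatrix}.
\]
So $\Gamma_{\Psi_\zeta}$ is contained in the group $\mathbf H=\GG_m\ltimes\GG_a^b$ of all matrices
\[
 (x,v)=[x]\oplus\bigoplus_{n\in\mathcal N}\begin{bmatrix}x^n&0\\ v_n&1_{b_n}\end{bmatrix}.
\]

\begin{lemma}\label{nolinear}
Let $n\in\mathcal N$ and $\lambda_0,\dots,\lambda_{b_n}\in\FF[t]$, and put $\Lambda=\sum_{i\ge1}\lambda_i\cL_{ni}-\lambda_0$. If $\Lambda/\overline\Omega^{\,n}$ is algebraic over $\ok(t)$, then $\lambda_i=0$ for all $i\ge1$.
\end{lemma}

\begin{proof}
We may assume that $\FF$ contains all values of the $c_{ni}$. Put $u_d=\sum_{i\ge1}\lambda_ic_{ni}(d)$. These polynomials lie in a finite subset of $\FF[t]$.

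An algebraic meromorphic function has only finitely many poles, so $\Lambda(\theta^{q^N})=0$ for all large $N$. At $t=\theta^{q^N}$ the function $(H_n\Omega^n)^{(d)}$ vanishes if $d<N$. If $d=N+j$, then by \eqref{AT} it takes the value $(\Gamma_n\Omega(\theta)^nS_j(n))^{q^N}$. Taking $q^N$-th roots, we get
\[
 \Gamma_n\Omega(\theta)^n\sum_{j\ge0}u_{N+j}^{(-N)}(\theta)\,S_j(n)=\lambda_0^{(-N)}(\theta).
\]
The field $k_\infty(\eta)$ is totally ramified over $k_\infty$. So the $q^N$-th power map of $\FF$ extends to a continuous automorphism of $\FF k_\infty(\eta)$ which fixes $k_\infty(\eta)$. Applying it gives
\begin{equation}\label{shifted}
 \Gamma_n\Omega(\theta)^n\sum_{j\ge0}u_{N+j}(\theta)\,S_j(n)=\lambda_0(\theta)\qquad(N\ge N_0).
\end{equation}

The right side does not depend on $N$. Hence the differences $\delta_d=u_d(\theta)-u_{d+1}(\theta)$ satisfy $\sum_j\delta_{N+j}S_j(n)=0$ for all $N\ge N_0$. Choose $N\ge N_0$ with $|\delta_N|$ maximal. Since $S_0(n)=1$ and $|S_j(n)|\le|\theta|^{-1}$ for $j\ge1$, we must have $\delta_N=0$. So $u_d$ equals a fixed polynomial $u$ for all $d\ge N_0$.

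Now \eqref{shifted} reads $\Gamma_n\Omega(\theta)^nu(\theta)\zeta_C(n)=\lambda_0(\theta)$, where $|\zeta_C(n)|=1$. If $u\neq0$, then $|\Omega(\theta)|^n=|\theta|^{-nq/(q-1)}$ is an integral power of $|\theta|$, so $q-1$ divides $n$. In every case, therefore, the coefficient of each power of $t$ in $\sum_{i\ge1}\lambda_ic_{ni}$ is a sequence in $\mathcal C_n$. The $c_{ni}$ are independent modulo $\mathcal C_n$, so $\lambda_i=0$ for all $i\ge1$.
\end{proof}

\begin{proposition}\label{zeta}
We have $\Gamma_{\Psi_\zeta}=\mathbf H$. In particular, $\tilde\pi$ and the $b$ values $\zeta(c_{ni},n)$ are algebraically independent over $\ok$.
\end{proposition}

\begin{proof}
Write $\Gamma^\circ$ for the identity component of $\Gamma_{\Psi_\zeta}$. We argue with points over an algebraic closure of $\bk=\FF(t)$. Since $\overline\Omega$ is transcendental over $\ok(t)$, the group $\Gamma^\circ$ maps onto $\GG_m$. It therefore contains a maximal torus of $\mathbf H$. By the conjugacy of maximal tori, this torus consists of the points $\bigl(x,(a_n(x^n-1))_n\bigr)$ for some fixed columns $a_n$. The group $\Gamma^\circ$ is the product of this torus and $V=\Gamma^\circ\cap\GG_a^b$. Moreover $V$ is stable under the action $(v_n)\mapsto(x^nv_n)$ of $\GG_m$.

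Suppose that $V\ne\GG_a^b$. Then some nonzero additive polynomial vanishes on $V$, and we may take it to be homogeneous for the action of $\GG_m$. The monomial $v_{ni}^{p^j}$ has weight $np^j$, and the elements of $\mathcal N$ are prime to $p$. So this polynomial is a power of a nonzero linear form $\sum_i\lambda_iv_{ni}$ involving a single $n$. On $\Gamma^\circ$ we then have an identity
\[
 \sum_{i\ge1}\lambda_iv_{ni}=\lambda_0(1-x^n).
\]

Since $\Gamma^\circ$ is smooth and defined over $\bk$, there is also a nontrivial identity of this form with all $\lambda_i\in\FF[t]$. As $x^n$ is not identically $1$ on $\Gamma^\circ$, some $\lambda_i$ with $i\ge1$ is nonzero. Now $\Psi_\zeta\cdot(x,v)=\bigl(\overline\Omega x,(\cL_nx^n+v_n)_n\bigr)$. Hence the regular function $(\sum_{i\ge1}\lambda_iv_{ni}-\lambda_0)/x^n$ is constant on $\Psi_\zeta\Gamma^\circ$, with value $\Lambda/\overline\Omega^{\,n}$. By Theorem~\ref{galois}(b) this value is algebraic, contrary to Lemma~\ref{nolinear}.

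So $V=\GG_a^b$ and $\Gamma_{\Psi_\zeta}=\mathbf H$. The last assertion follows from Theorem~\ref{galois}(a).
\end{proof}

\subsection{Gamma values and zeta values together}

\begin{theorem}\label{joint}
Let $\Sigma$ be a finite set of gamma values which contains $(-1)!$, and let $\rho(\Sigma)$ be the dimension of the $\QQ$-vector space spanned by their symbols. For finitely many positive integers $n$ prime to $p$, let $\mathcal V_n$ be a finite-dimensional subspace of $\mathcal C$. Then the field generated over $\ok$ by $\Sigma$ and the values $\zeta(c,n)$, $c\in\mathcal V_n$, has transcendence degree
\[
 \rho(\Sigma)+\sum_n\dim\bigl(\mathcal V_n/(\mathcal V_n\cap\mathcal C_n)\bigr).
\]
\end{theorem}

\begin{proof}
Choose the $c_{ni}\in\mathcal V_n$ to give a basis of $\mathcal V_n/(\mathcal V_n\cap\mathcal C_n)$. By \eqref{euler}, the field in question is generated by $\Sigma$ and the $\zeta(c_{ni},n)$.

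Let $X$ be a cyclotomic curve on which all the $E_\mu$, $\mu\in\Sigma$, are defined, and let $\Psi_\Sigma$ be the diagonal Frobenius product formed from them. Regard $\Psi_\zeta$ as a Frobenius product on $X$. By Theorem~\ref{galois}(a) and Proposition~\ref{zeta}, its Galois group still has dimension $1+b$, and so it is still $\mathbf H$.

The Galois group $\Gamma$ of $\Psi_\Sigma\oplus\Psi_\zeta$ lies in $\GG_m^{\#\Sigma}\times\mathbf H$, and by Theorem~\ref{galois}(c) it maps onto $\mathbf H$. Every point of $\GG_a^b$ is a commutator in $\mathbf H$, and a commutator in $\Gamma$ has trivial component in $\GG_m^{\#\Sigma}$. So $\Gamma$ contains $\{1\}\times\GG_a^b$. This subgroup is the kernel of the projection of $\Gamma$ onto the Galois group of $\Psi_\Sigma\oplus[\,\overline\Omega\,]$. Since $\overline\Omega(\theta)=1/(-1)!$, the latter group has dimension $\rho(\Sigma)$ by Theorem~\ref{gamma}. Hence $\dim\Gamma=\rho(\Sigma)+b$, and Theorem~\ref{galois}(a) completes the proof.
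\end{proof}

\begin{remark}
Theorem~\ref{joint} says that the relations among all these numbers are accounted for by the monomials with zero symbol, by linearity in $c$, and by \eqref{frobenius} and \eqref{euler}. If we keep only arithmetic gamma values and the sequence $c=1$, we recover the main theorem of \cite{CPTY10}.
\end{remark}

\subsection{Comparison with periods of $t$-motives}

Let $\mathcal P$ be the field generated over $\ok$ by the entries of the period matrices of all rigid analytically trivial Anderson $t$-motives. Our last result shows that the aperiodic values lie outside the scope of \cite{P08}.

\begin{corollary}\label{notperiod}
If $y$ is irrational, then every gamma value $\Pi(x,y)$ is transcendental over $\mathcal P$. If $c\in\mathcal C$ is not eventually periodic, then $\zeta(c,n)$ is transcendental over $\mathcal P$ for every $n\ge1$.
\end{corollary}

\begin{proof}
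By \eqref{frobenius} we may assume that $p\nmid n$. Let $E$ be the function $E_{\Pi(x,y)}$ in the first case, and $\cL_{c,n}$ in the second. Suppose that the value in question is algebraic over $\mathcal P$. By Section~\ref{motives}, it is then algebraic over $\ok(\Psi(\theta))$, where $\Psi$ is the Frobenius product of a constant sequence. We may assume that $\overline\Omega$ is a block of $\Psi$.

Apply Theorem~\ref{lifting} to $\Psi$, and also to the block sum of $\Psi$ with the Frobenius product which has $E$ as an entry. Comparing the two transcendence degrees shows that $E$ is algebraic over $\ok(X)(\Psi)$. This field is stable under twisting, because the sequence defining $\Psi$ is constant. So all the twists $E^{(j)}$ are algebraic over it. They therefore generate a field of finite transcendence degree over $\ok(X)$.

In the first case, $E^{(j)}$ is the function attached to $\Pi(x,q^jy)$. Choose $a$ such that $\{ax\}$ is monic. The sequences $\beta(a)$ of these values are successive shifts of the digit sequence of $y$, up to sign. They are linearly independent in $\mathcal S$, because the digits are not eventually periodic. By Theorems~\ref{gamma} and~\ref{lifting}, the $E^{(j)}$ are algebraically independent, a contradiction.

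In the second case, suppose that $c$ takes its values in $\FF_{q^\ell}$. Then $E^{(\ell j)}=\cL_{c_j,n}$, where $c_j$ is the sequence $c$ preceded by $\ell j$ zeros. The $c_j$ are linearly independent modulo $\mathcal C_n$, because $c$ is not eventually periodic. Proposition~\ref{zeta} and Theorem~\ref{lifting} give the same contradiction.
\end{proof}

\begin{thebibliography}{CPTY10}

\bibitem[AF23]{AF23} B. Adamczewski and C. Faverjon, \emph{A new proof of Nishioka's theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris \textbf{361} (2023); arXiv:2210.14528.

\bibitem[ABP04]{ABP04} G. W. Anderson, W. D. Brownawell and M. A. Papanikolas, \emph{Determination of the algebraic relations among special $\Gamma$-values in positive characteristic}, Ann. of Math. (2) \textbf{160} (2004), 237--313.

\bibitem[AT90]{AT90} G. W. Anderson and D. S. Thakur, \emph{Tensor powers of the Carlitz module and zeta values}, Ann. of Math. (2) \textbf{132} (1990), 159--191.

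\bibitem[AT09]{AT09} G. W. Anderson and D. S. Thakur, \emph{Multizeta values for $\FF_q[t]$, their period interpretation, and relations between them}, Int. Math. Res. Not. IMRN (2009), 2038--2055.

\bibitem[CPTY10]{CPTY10} C.-Y. Chang, M. A. Papanikolas, D. S. Thakur and J. Yu, \emph{Algebraic independence of arithmetic gamma values and Carlitz zeta values}, Adv. Math. \textbf{223} (2010), 1137--1154; arXiv:0909.0096.

\bibitem[CPY10]{CPY10} C.-Y. Chang, M. A. Papanikolas and J. Yu, \emph{Geometric gamma values and zeta values in positive characteristic}, Int. Math. Res. Not. IMRN (2010); arXiv:0905.2876.

\bibitem[CY07]{CY07} C.-Y. Chang and J. Yu, \emph{Determination of algebraic relations among special zeta values in positive characteristic}, Adv. Math. \textbf{216} (2007), 321--345.

\bibitem[D06]{D06} L. Denis, \emph{Ind\'ependance alg\'ebrique de logarithmes en caract\'eristique $p$}, Bull. Austral. Math. Soc. \textbf{74} (2006), 461--470.

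\bibitem[DN03]{DN03} D. Duverney and Ku. Nishioka, \emph{An inductive method for proving the transcendence of certain series}, Acta Arith. \textbf{110} (2003), 305--330.

\bibitem[G88]{G88} D. Goss, \emph{The $\Gamma$-function in the arithmetic of function fields}, Duke Math. J. \textbf{56} (1988), 163--191.

\bibitem[MP03]{MP03} B. H. Matzat and M. van der Put, \emph{Iterative differential equations and the Abhyankar conjecture}, J. Reine Angew. Math. \textbf{557} (2003), 1--52.

\bibitem[MFP86]{MFP86} M. Mend\`es France and A. J. van der Poorten, \emph{Automata and the arithmetic of formal power series}, Acta Arith. \textbf{46} (1986), 211--214.

\bibitem[MFY97]{MFY97} M. Mend\`es France and J.-Y. Yao, \emph{Transcendence and the Carlitz--Goss gamma function}, J. Number Theory \textbf{63} (1997), 396--402.

\bibitem[N96]{N96} Ku. Nishioka, \emph{Mahler Functions and Transcendence}, Lecture Notes in Math. 1631, Springer, 1996.

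\bibitem[P08]{P08} M. A. Papanikolas, \emph{Tannakian duality for Anderson--Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. \textbf{171} (2008), 123--174.

\bibitem[T91]{T91} D. S. Thakur, \emph{Gamma functions for function fields and Drinfeld modules}, Ann. of Math. (2) \textbf{134} (1991), 25--64.

\bibitem[W22]{W22} F.-T. Wei, \emph{Algebraic relations among special gamma values and the Chowla--Selberg phenomenon over function fields}, arXiv:2207.01165.

\bibitem[Y06]{Y06} J.-Y. Yao, \emph{A transcendence criterion in positive characteristic and applications}, C. R. Math. Acad. Sci. Paris \textbf{343} (2006), 699--704.

\end{thebibliography}

\end{document}
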